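\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Scalar Curvature and the Fibers of Maps to $T^{n-2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a homotopy class $\alpha=(\alpha_1,\ldots,\alpha_{n-2})$ of maps from a closed, oriented Riemannian $n$--manifold to $T^{n-2}$, let $\|\alpha\|_{Th}$ be the least Thurston complexity of a regular fiber. In every dimension $n\geq 3$ we prove the sharp inequality
$$4\pi\|\alpha\|_{Th}\leq \|R_M^-\|_{L^q}\prod_{j=1}^{n-2}\|\alpha_j\|_{L^p},\qquad \frac1q+\frac{n-2}{p}=1,$$
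for $n-2\leq p\leq n+\sqrt{2(n-1)}$, and we describe the case of equality for $p>1$. The case $n=3$, $p=2$ is the theorem of Kronheimer--Mrowka, Stern and Bray--Stern. In dimension three, the range $1\leq p\leq 5$ is optimal. Consequences include a characterization of $\|\alpha\|_{Th}$ by scalar curvature in all dimensions, and a sharp volume comparison with the product of a hyperbolic surface and a flat torus.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ denotes a closed, oriented Riemannian manifold of dimension $n\geq 3$, connected unless we say otherwise, and $k:=n-2$. A homotopy class of maps $v=(v_1,\ldots,v_k):M\to T^k=\mathbb{R}^k/\mathbb{Z}^k$ is the same thing as a $k$--tuple $\alpha=(\alpha_1,\ldots,\alpha_k)$ of classes in $H^1(M;\mathbb{Z})$. Its geometric size is measured by the norms
$$\|\alpha_j\|_{L^p}:=\inf\{\|dv_j\|_{L^p}\mid v_j:M\to \mathbb{R}/\mathbb{Z}\text{ represents }\alpha_j\}.$$
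The regular fibers of $v$ are closed, oriented surfaces, and we measure the topological size of $\alpha$ by
\begin{equation}\label{th.def}
\|\alpha\|_{Th}:=\min\{\chi_-(v^{-1}\{y\})\mid v\in\alpha\text{ smooth, }y\text{ a regular value of }v\},
\end{equation}
where $\chi_-$ is the sum of $\max\{0,-\chi\}$ over connected components. For $n=3$, this is the Thurston norm \cite{Th}. In general, it is at least the minimum of $\chi_-$ among embedded surfaces dual to $\alpha_1\cup\cdots\cup\alpha_k$.

For a nontrivial harmonic map $u:M^3\to S^1$ with level sets $\Sigma_\theta$, Stern \cite{St} proved that
\begin{equation}\label{stern.id}
4\pi\int_{S^1}\chi(\Sigma_\theta)\,d\theta\geq \int_M\big(|du|^{-2}|Hess(u)|^2+R_M\big)|du|,
\end{equation}
where $R_M$ is the scalar curvature. If $M$ has no nonseparating spheres, then \eqref{stern.id} and the refined Kato inequality show that $\phi=|du|$, which has $\|\phi\|_{L^2}=\|\alpha\|_{L^2}$, satisfies
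\begin{equation}\label{stern.cor}
\int_M\big(R_M+\tfrac32|d\log\phi|^2\big)\phi\leq -4\pi\|\alpha\|_{Th}.
\end{equation}
In \cite[Remark 2.1]{St}, Stern raised the prospect of controlling fibers in dimensions $n\geq4$. Our main result extends \eqref{stern.cor} to all dimensions and to a range of exponents, with no assumption on the topology of $M$. Set
$$p_n:=n+\sqrt{2(n-1)},\qquad c_p:=(n-2)\big(n-1-\tfrac12(p-n)^2\big),$$
and note that $c_p\geq 0$ for $n-2\leq p\leq p_n$.

\begin{theorem}\label{main.thm}
Let $n-2\leq p\leq p_n$, and let $\alpha\in[M:T^k]$ have $\|\alpha\|_{Th}>0$. Then
\begin{equation}\label{main.ineq}
\inf_\phi\int_M\big(R_M+c_p|d\log\phi|^2\big)\phi^k\leq -4\pi\|\alpha\|_{Th},
\end{equation}
where $\phi$ ranges over the smooth positive functions with $\|\phi\|_{L^p}^k=\prod_{j=1}^k\|\alpha_j\|_{L^p}$.
\end{theorem}

For $n=3$ and $p=2$ we have $c_p=\frac32$, as in \eqref{stern.cor}. For $p=n$, the theorem is a conformally invariant bound for the Yamabe constant:
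$$Y(M,[g])\prod_{j}\|\alpha_j\|_{L^n}\leq-4\pi\|\alpha\|_{Th}.$$
The principal application concerns the negative part $R_M^-:=\max\{0,-R_M\}$ of the scalar curvature.

\begin{theorem}\label{thurst.thm}
Let $n-2\leq p\leq p_n$, and define $q\in(1,\infty]$ by $\frac1q+\frac kp=1$. Then every $\alpha\in[M:T^k]$ satisfies
\begin{equation}\label{thurst.bd}
4\pi\|\alpha\|_{Th}\leq\|R_M^-\|_{L^q}\prod_{j=1}^k\|\alpha_j\|_{L^p}.
\end{equation}
Suppose that equality holds with $p>1$ and $\|\alpha\|_{Th}>0$. Then the $\alpha_j$ are represented by mutually orthogonal parallel forms, and there is a Riemannian covering $\Sigma\times\mathbb{R}^k\to M$, where $\Sigma$ is a closed surface of constant negative curvature.
\end{theorem}

For $n=3$ and $p=q=2$, the estimate \eqref{thurst.bd} is due to Kronheimer and Mrowka \cite{KM} for irreducible manifolds, to Stern \cite{St} in the absence of nonseparating spheres, and to Bray and Stern \cite{BS} in general. For $n=3$ and $p=1$ it is the classical area bound for stable minimal surfaces \cite{SY1}, and the case $n=p=3$ follows from that one by passing to a Yamabe metric; compare Reznikov \cite{Rez}.

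We know of no earlier version of \eqref{thurst.bd} for $n\geq4$. The nearest results are Zhu's area bound for spheres in $S^2\times T^{n-2}$, $n\leq 7$, under a positive lower bound on $R_M$ \cite{Zhu}, the volume bound of Chen and Jin for hypersurfaces in the product of a hyperbolic $3$--manifold with a circle \cite{CJ}, and the Seiberg--Witten estimates for $4$--manifolds carrying monopole classes \cite{LeB}. Higher--dimensional relatives of the formula \eqref{stern.id} appear in work of Hirsch \cite{Hir} and, for K\"ahler surfaces, of Sha \cite{Sha}.

The constant in \eqref{thurst.bd} is optimal for every manifold and every class. Thus the description of the Thurston norm in \cite{KM,St,BS} persists in all dimensions.

\begin{corollary}\label{char.cor}
If $n-2<p\leq p_n$, then for every $\alpha\in[M:T^k]$,
$$\|\alpha\|_{Th}=\frac{1}{4\pi}\inf_{g}\ \|R_g^-\|_{L^q(g)}\prod_{j=1}^k\|\alpha_j\|_{L^p(g)},$$
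where $g$ ranges over all Riemannian metrics on $M$.
\end{corollary}

The condition $p\geq n-2$ is forced by the relation between $p$ and $q$, which expresses scale invariance. An upper bound on $p$ is also necessary.

\begin{theorem}\label{sharp.thm}
If $n+\sqrt{2(n-1)(n-2)}<p<\infty$ and $\Sigma$ is a closed, oriented surface of genus at least two, then \eqref{thurst.bd} fails for some metric on $\Sigma\times T^k$. In particular, for $n=3$ the finite exponents for which \eqref{thurst.bd} always holds are exactly $1\leq p\leq5$.
\end{theorem}

The endpoint $p=n-2$ of Theorem \ref{thurst.thm} yields a volume comparison.

\begin{corollary}\label{vol.cor}
Let $\Sigma$ be a closed, oriented surface of curvature $-1$, let $\mathbb{T}$ be a flat $k$--torus, and let $f:M\to\Sigma\times\mathbb{T}$ be a smooth map whose second component is $1$--Lipschitz. If $R_M\geq-2$, then
$$\Vol(M)\geq|\deg f|\,\Vol(\Sigma\times\mathbb{T}).$$
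\end{corollary}

\begin{remark}
For $n\geq4$, we do not know whether \eqref{thurst.bd} holds when $p_n<p\leq n+\sqrt{2(n-1)(n-2)}$. Also, Theorem \ref{main.thm} extends \eqref{stern.cor}; it is not a formula for the fibers of one distinguished map, as \eqref{stern.id} is.
\end{remark}

The proofs use the dimension descent of Schoen and Yau \cite{SY2} in place of harmonic maps. The usual descent minimizes areas weighted by eigenfunctions, and gives no upper bound for the area of the final surface. We instead carry the functions $|dv_j|$ along as potentials, and choose each weight by solving a nonlinear equation for a variant of Perelman's weighted scalar curvature \cite{Per}. The coarea formula then lets each potential pay for the weighted area of one slice. This is done in Section \ref{slice.sec}.

For $n\geq8$ the slices may be singular. Here we adapt ideas from recent work on the positive mass theorem: Gromov's $\mu$--bubbles \cite{Gro}, the shielding principle of Lesourd--Unger--Yau \cite{LUY}, and the blow--up of the singular set developed by Bi--Hao--He--Shi--Zhu \cite{BHHSZ}, Brendle--Wang \cite{BW} and Bi--Zhu \cite{BZ}. Since we must retain both the sharp constant and the homotopy class, we give the argument in full, constructing the required barrier in Section \ref{sing.sec}. Theorems \ref{main.thm} and \ref{thurst.thm} and Corollary \ref{char.cor} are proved in Section \ref{thurst.sec}, and the remaining statements in Section \ref{other.sec}.

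\section{Derivation of the slicing inequality}\label{slice.sec}

In this section and the next, $M$ may be disconnected. Put
$$\gamma_k:=4+\frac2k.$$
All of our upper bounds for $\|\alpha\|_{Th}$ come from the following statement, in which the map $v$ is arbitrary.

\begin{theorem}\label{slice.thm}
Let $v:M\to T^k$ be a smooth map in the class $\alpha$, and let $t_1,\ldots,t_k>0$. Let $G_j\geq t_j|dv_j|$ and $F\geq0$ be smooth functions such that
$$\int_M\gamma_k|d\xi|^2+\Big(R_M+F-\sum_{j=1}^kG_j\Big)\xi^2\geq0\quad\text{for all }\xi\in C^\infty(M).$$
Then
$$4\pi\,t_1\cdots t_k\|\alpha\|_{Th}\leq\int_M\Big(\frac{F}{k+1}\Big)^{k+1}.$$
\end{theorem}

In particular, by approximation, every smooth $v\in\alpha$ satisfies
$$4\pi\|\alpha\|_{Th}\leq(n-1)^{1-n}\int_M\big(|dv_1|+\cdots+|dv_{n-2}|-R_M\big)_+^{n-1}.$$
We begin with two elementary facts.

\begin{lemma}\label{pde.lem}
Let $a,b>0$, and let $f\in C^\infty(M\times\mathbb{R})$ satisfy $f(\cdot,-s_0)>0>f(\cdot,s_0)$ for some $s_0>0$. Then $-a\Delta w-b|dw|^2=f(x,w)$ has a smooth solution.
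\end{lemma}

\begin{proof}
For $y=e^{bw/a}$, the equation reads $-\Delta y=ba^{-2}yf(x,\frac ab\log y)$. The constants $e^{-bs_0/a}<e^{bs_0/a}$ are a subsolution and a supersolution.
\end{proof}

\begin{lemma}\label{top.lem}
Let $k\geq2$, let $M'$ be a regular fiber of a smooth map $u:M\to\mathbb{R}/\mathbb{Z}$ representing $\alpha_1$, and let $\alpha'=(\alpha_2,\ldots,\alpha_k)|_{M'}$. Then $\|\alpha\|_{Th}\leq\|\alpha'\|_{Th}$.
\end{lemma}

\begin{proof}
By the homotopy extension property, any smooth $v'\in\alpha'$ extends to a smooth map $\bar v$ on $M$ representing $(\alpha_2,\ldots,\alpha_k)$. Each regular fiber of $v'$ is a regular fiber of $(u,\bar v)$.
\end{proof}

To accommodate singularities, we prove a version of Theorem \ref{slice.thm} which allows an arbitrary error term, provided that the error is far from most fibers. Let $\ell>0$ and $E$ be smooth functions on $M$. Write $d_\ell$ for the distance in the metric $\ell^2g$, which may be infinite, and set
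$$K_j(y_j):=\{x\in M\mid d_\ell(x,v_j^{-1}\{y_j\})\leq16\}.$$
Call $y\in T^k$ \emph{safe} if
$$\spt E\cap\bigcap_{1\leq j\leq n-6}K_j(y_j)=\varnothing.$$
For $n\leq6$, this just means that $E\equiv0$. By compactness, the safe values form an open set.

\begin{proposition}\label{shield.prop}
Let $v\in\alpha$, $t_j>0$, $G_j\geq t_j|dv_j|$, $F\geq 0$, $\ell>0$ and $E$ be smooth data as above, and suppose that for all $\xi\in C^\infty(M)$,
\begin{equation}\label{hyp}
\int_M\gamma_k|d\xi|^2+\Big(R_M+E+F-\sum_{j=1}^kG_j-2|d\log\ell|^2-k\ell^2\Big)\xi^2\geq0.
\end{equation}
If $\theta\in[0,1]$ is the measure of the set of safe values, then
$$4\pi\theta\,t_1\cdots t_k\|\alpha\|_{Th}\leq\int_M\Big(\frac{F}{k+1}\Big)^{k+1}.$$
\end{proposition}

Theorem \ref{slice.thm} follows by taking $E=0$ and $\ell$ constant, replacing $F$ with $F+k\ell^2$, and letting $\ell\to0$. A reader interested only in Theorem \ref{slice.thm} for $n\leq7$ may discard $E$, $\ell$ and $h$ below, together with Step 4.

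\begin{proof}[Proof of Proposition \ref{shield.prop}]
We argue by induction on $k$. Steps 1--3 apply to all $k\geq1$, and settle the case $k=1$.

\smallskip
\emph{Step 1: The weight.} Set $\epsilon:=\frac1{2k}$ and
$$V:=R_M+E-\sum_{j\geq2}G_j-2|d\log\ell|^2-k\ell^2.$$
Given $\eta>0$, use Lemma \ref{pde.lem} to solve
\begin{equation}\label{w.eq}
V-2\Delta w-(1-\epsilon)|dw|^2=-ke^{w/k}+\eta e^{-w},
\end{equation}
and write $W:=e^w$ and $\phi:=W^{1/k}$. Multiplying by $W$ and integrating gives
$$\int_MW\big(V+(1+\epsilon)|dw|^2\big)=\eta\Vol(M)-k\int_M\phi^{k+1}.$$
For $\xi=W^{1/2}$ we have $\gamma_k|d\xi|^2=(1+\epsilon)W|dw|^2$, so \eqref{hyp} yields
\begin{align*}
\int_MWG_1&\leq\int_M(F\phi^k-k\phi^{k+1})+\eta\Vol(M)\\
&\leq\int_M\Big(\frac F{k+1}\Big)^{k+1}+\eta\Vol(M).
\end{align*}
By the coarea formula, the left side is at least $t_1\int_0^1\big(\int_{v_1^{-1}\{y_1\}}W\big)dy_1$. Let $\theta(y_1)$ be the measure of the set of $y'\in T^{k-1}$ for which $(y_1,y')$ is safe. By the theorems of Fubini and Sard, and since $\eta$ is arbitrary, it suffices to show that
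\begin{equation}\label{goal}
4\pi\theta(y_1)\,t_2\cdots t_k\|\alpha\|_{Th}\leq\int_{v_1^{-1}\{y_1\}}W
\end{equation}
for each regular value $y_1$ of $v_1$. We may assume that $y_1=0$, that $\theta(0)>0$, and that $\Sigma_0:=v_1^{-1}\{0\}$ is nonempty. In particular, $E\equiv0$ if $n\leq6$.

\smallskip
\emph{Step 2: The hypersurface.} If $n\leq6$, set $h:=0$. If $n\geq7$, fix $0<\beta_0<\frac\pi2$ and mollify $\min\{\beta_0,\frac{3}{25}(d_\ell(\cdot,\Sigma_0)-\frac12)_+\}$. This gives a smooth function $\beta:M\to[0,\beta_0]$ which vanishes near $\Sigma_0$, equals $\beta_0$ where $d_\ell(\cdot,\Sigma_0)\geq14$, and has $|d\beta|\leq\ell/8$. Set $h:=\ell\tan\beta$, so that
\begin{equation}\label{h.bd}
|dh-h\,d\log\ell|\leq\tfrac18(h^2+\ell^2).
\end{equation}

For $z\in BV(M;\mathbb{Z})$, a local lift of $v_1$ to $\mathbb{R}$ defines an integer--valued function $U:=\lfloor v_1\rfloor+z$. Changing the lift adds a constant, so the measure $|DU|$ is globally defined. Choose $z$ to minimize
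$$\int_MW|DU|+\int_MWh|z|.$$
A minimizer exists by $BV$ compactness. Indeed, a minimizing sequence has bounded variation, and the Poincar\'e inequality bounds it in $L^1$ after we subtract integer constants on the components where $h\equiv0$. Comparison with $z=0$ gives
\begin{equation}\label{mass.bd}
\int_MW|DU|+\int_MWh|z|\leq\int_{\Sigma_0}W.
\end{equation}

If $n\geq7$ and $\beta_0$ is close enough to $\frac\pi2$, we claim that
\begin{equation}\label{confine}
\spt|DU|\subset\{d_\ell(\cdot,\Sigma_0)\leq15\}.
\end{equation}
Fix $s_0>0$ so small that $B_{s_0}(x)\subset\{d_\ell(\cdot,\Sigma_0)\geq14\}$ whenever $d_\ell(x,\Sigma_0)\geq15$. For such $x$, put $m(s):=\int_{B_s(x)}|z|$. Comparison with $z1_{M\setminus B_s(x)}$ gives $\int_{B_s(x)}|Dz|\leq Cm'(s)$ for almost every $s<s_0$. Since $|z|\leq|z|^{n/(n-1)}$, the Sobolev inequality gives $m^{(n-1)/n}\leq Cm'$, with $C$ independent of $\beta_0$. Hence either $z=0$ near $x$, or $m(s_0)\geq (s_0/nC)^n$. By \eqref{mass.bd}, the second alternative is impossible once $\tan\beta_0$ is large. This proves \eqref{confine}, and we fix such a $\beta_0$.

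Next, consider locally the nested sets $\Omega_i:=\{U\geq i\}$. Away from $\Sigma_0$, normalize the lift so that $U=z$, and put $h_i:=h$ for $i\geq1$ and $h_i:=-h$ for $i\leq0$. Near $\Sigma_0$, put $h_i:=0$. Using the competitor $z-1_{\Omega_i}+1_\Omega$ and the coarea formula, we see that $\Omega_i$ locally minimizes
$$\Omega\mapsto\int_{\partial^*\Omega}W+\int_\Omega Wh_i.$$
We use the following standard properties of such minimizers (see \cite[Part III]{Mag}, and \cite{Mor} for the Riemannian setting).
\begin{itemize}
\item[(a)] Each $\partial\Omega_i$ is smooth outside a closed singular set of Hausdorff dimension at most $n-8$, which is empty if $n\leq7$.
\item[(b)] The $\partial\Omega_i$ satisfy uniform lower area density bounds. In particular, they form a locally finite family.
\item[(c)] Blow--ups, with varying centers and with scales tending to zero, subconverge to perimeter minimizers in $\mathbb{R}^n$, and limits of singular points are singular.
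\end{itemize}
Let $\cS\subset M$ be the union of the singular sets, which is compact. Since $h_{i+1}\geq h_i$, the strong maximum principle shows that two of the $\partial\Omega_i$ which touch at a point outside $\cS$ agree near that point. Therefore
$$\Sigma:=\spt|DU|\setminus\cS$$
is a smooth, properly embedded, two--sided hypersurface of $M\setminus\cS$, across which $U$ jumps by a locally constant multiplicity. Moving one sheet of $\Sigma$ as above, we see that $\Sigma$ is stable under compactly supported variations for the equation
$$H+w_\nu=\hat h.$$
Here $\nu$ is the unit normal, $H=\operatorname{div}_\Sigma\nu$, and locally $\hat h=\pm h$. In particular, $H$ is bounded.

\smallskip
\emph{Step 3: Stability.} Write $\nabla$ for the gradient along $\Sigma$, and $A$ for the second fundamental form. For $\zeta\in C_c^\infty(\Sigma)$, the second variation formula gives
\begin{equation}\label{stab}
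\int_\Sigma W|\nabla\zeta|^2\geq\int_\Sigma W\big(|A|^2+Ric(\nu,\nu)-Hess(w)(\nu,\nu)+\hat h_\nu\big)\zeta^2.
\end{equation}
By the Gauss equation and the identity $\Delta w=\Delta_\Sigma w+Hw_\nu+Hess(w)(\nu,\nu)$, twice the expression in parentheses equals
$$\big(R_M-2\Delta w-(1-\epsilon)|dw|^2\big)-R_\Sigma+2\Delta_\Sigma w+(1-\epsilon)|\nabla w|^2+N,$$
where
$$N:=|A|^2-\epsilon w_\nu^2+\hat h^2+2\hat h_\nu.$$
We have $|A|^2\geq(\hat h-w_\nu)^2/(k+1)$. If $n\leq6$, then $N\geq0$, because $h=0$ and $\epsilon\leq\frac1{k+1}$. If $n\geq7$, minimizing over $w_\nu$ gives
$$\frac{(\hat h-w_\nu)^2}{k+1}-\frac{w_\nu^2}{2k}\geq-\frac{h^2}{k-1}\geq-\frac{h^2}{4},$$
while \eqref{h.bd} gives $2|h_\nu|\leq\frac34h^2+2(\partial_\nu\log\ell)^2+\frac14\ell^2$. In either case,
$$N\geq-2(\partial_\nu\log\ell)^2-\ell^2.$$
Now take $\zeta=W^{-1/2}\xi$ in \eqref{stab}, integrate the term $\Delta_\Sigma w$ by parts, and use \eqref{w.eq}. For all $\xi\in C_c^\infty(\Sigma)$, we obtain
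\begin{equation}\label{stab.2}
\int_\Sigma2|\nabla\xi|^2+2\xi\langle\nabla\xi,\nabla w\rangle-\frac{k-1}{2k}\xi^2|\nabla w|^2+V_\Sigma[\ell]\,\xi^2\geq0,
\end{equation}
where
$$V_\Sigma[\ell]:=R_\Sigma+E+k\phi-\sum_{j\geq2}G_j-2|\nabla\log\ell|^2-(k-1)\ell^2.$$

If $k=1$, then $\Sigma$ is a closed surface, $E=0$ and $\phi=W$. Taking $\xi$ to be the indicator function of a component $\Gamma$ and applying Gauss--Bonnet, we find $4\pi\chi_-(\Gamma)\leq\int_\Gamma W$. Parallel copies of the components, taken according to multiplicity, form an embedded surface dual to $\alpha$, and hence a regular fiber of a map in $\alpha$. So \eqref{goal} follows from \eqref{mass.bd}.

From now on, let $k\geq2$, and put $Y:=\frac{k-1}{2k}\nabla w$. The first three terms of \eqref{stab.2} add up to $\gamma_{k-1}|\nabla\xi|^2-\frac{2k}{k-1}|\nabla\xi-\xi Y|^2$. Hence
\begin{equation}\label{stab.3}
\int_\Sigma\gamma_{k-1}|\nabla\xi|^2+V_\Sigma[\ell]\,\xi^2\geq2\int_\Sigma|\nabla\xi-\xi Y|^2.
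\end{equation}

\smallskip
\emph{Step 4: Making the singular set distant.} Embed $M$ isometrically in some $\mathbb{R}^L$, and let $r$ be the Euclidean distance to $\cS$. Fix $\tau>0$. We construct a smooth function $\hat\ell$ on $M\setminus\cS$, with $\hat\ell\geq\max\{\ell,c/r\}$ for some $c>0$, such that
\begin{equation}\label{stab.4}
\int_\Sigma\gamma_{k-1}|\nabla\xi|^2+\big(V_\Sigma[\hat\ell]+2\tau\big)\xi^2\geq0\quad\text{for all }\xi\in C_c^\infty(\Sigma).
\end{equation}
If $\cS=\varnothing$, set $r\equiv\infty$ and $\hat\ell=\ell$. Otherwise, write $\mathcal{L}:=\Delta_\Sigma+2\langle Y,\nabla\,\cdot\,\rangle$. Lemma \ref{barrier.lem} below provides a smooth function $P$ on $M\setminus\cS$, comparable to $r^{-3}$, with
$$\mathcal{L}P\leq C_1-c_1P^{5/3}\quad\text{on }\Sigma$$
for some $C_1,c_1>0$. Let $\psi:=1+\delta P$, where $\delta:=\tau/C_1$. Expanding $|\nabla\xi-\xi Y-\frac12\xi\nabla\log\psi|^2\geq0$ and integrating by parts, we find
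\begin{align*}
2\int_\Sigma|\nabla\xi-\xi Y|^2&\geq\int_\Sigma\Big(-\frac{\mathcal{L}\psi}{\psi}+\frac12|\nabla\log\psi|^2\Big)\xi^2\geq\int_\Sigma(J-\tau)\xi^2,
\end{align*}
where
$$J:=c_1\frac{\delta P}{\psi}P^{2/3}+\frac12\Big(\frac{\delta P}\psi\Big)^2|\nabla\log P|^2.$$

For $\sigma>0$, put $\hat\ell^2:=\ell^2+\sigma P^{2/3}$ and $\mu:=\sigma P^{2/3}/\hat\ell^2\in(0,1)$. Then $\nabla\log\hat\ell=(1-\mu)\nabla\log\ell+\frac\mu3\nabla\log P$, so by convexity,
$$V_\Sigma[\ell]-V_\Sigma[\hat\ell]\leq\tfrac29\mu|\nabla\log P|^2+(k-1)\sigma P^{2/3}.$$
Where $\delta P\geq2$, we have $\delta P/\psi\geq\frac23$, so the right side is at most $J$ as soon as $(k-1)\sigma\leq\frac23c_1$. The set $\{\delta P\leq2\}$ is compact in $M\setminus\cS$, and there the right side is at most $\tau$ for small $\sigma$. For such $\sigma$, \eqref{stab.4} follows from \eqref{stab.3}.

\smallskip
\emph{Step 5: A closed, smooth slice.} Let $\rho>0$ be small, and let $s>0$ be small depending on $\rho$. On $\{r>\rho\}$, smooth $U$ within distance $s$ of $\Sigma$, replacing each jump by a function of the signed distance to $\Sigma$ whose derivative is nonzero during the transition. Call the result $U_s$. The difference $U_s-v_1$ does not depend on the local lift, and is a smooth real function on $\{r>\rho\}$. Take a cutoff $\chi$ supported in $\{r>\rho\}$ and equal to $1$ on $\{r\geq2\rho\}$, and set
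$$u:=v_1+\chi\cdot(U_s-v_1)\mod\mathbb{Z}.$$
This is a smooth map representing $\alpha_1$. Let $M'$ be its fiber over a nonzero regular value, with the induced metric. In $\{r>2\rho\}$, the hypersurface $M'$ consists of parallel copies of $\Sigma$ at distance less than $s$, one for each unit of multiplicity.

By smoothly truncating $P$ at a large value, we obtain a smooth function $\ell'$ on $M$ such that
\begin{equation}\label{ell.bd}
\ell'=\hat\ell\ \text{ on }\{r\geq\rho\},\qquad\ell'\geq\max\Big\{\ell,\frac{c}{\max\{r,\rho\}}\Big\},
\end{equation}
with $c>0$ independent of $\rho$. As $s\to0$, the parallel copies converge smoothly to $\Sigma$ on compact subsets of $\{r>2\rho\}$. Hence, by \eqref{stab.4}, for small $s$ the form
$$\mathcal{Q}(\xi):=\int_{M'}\gamma_{k-1}|\nabla\xi|^2+\big(V_{M'}[\ell']+3\tau\big)\xi^2$$
is nonnegative on functions supported in $\{r>3\rho\}$. (The gradient term changes by a factor $1+o(1)$. Dividing by this factor changes the potential by $o(1)$, since the potential is bounded on the compact set in question.)

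Choose smooth $\chi_1,\chi_2\geq0$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in $\{r>3\rho\}$ and equals $1$ on $\{r\geq4\rho\}$. For every $\xi\in C^\infty(M')$,
\begin{align*}
\mathcal{Q}(\xi)&=\mathcal{Q}(\chi_1\xi)+\mathcal{Q}(\chi_2\xi)-\gamma_{k-1}\int_{M'}(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\xi^2\\
&\geq-C\int_{M'\cap\{r\leq4\rho\}}\xi^2,
\end{align*}
for some finite $C$ depending on all of our choices. Now set
$$F':=\chi_1\cdot(k\phi+3\tau),\qquad E':=E+C'\chi_3,$$
where $\chi_3\geq0$ is a cutoff supported in $\{r<5\rho\}$ and equal to $1$ on $\{r\leq4\rho\}$. If $C'$ is large, then $M'$ satisfies \eqref{hyp} with $k-1$ in place of $k$, for the restrictions of $(v_2,\ldots,v_k)$, $G_2,\ldots,G_k$, $F'$, $E'$ and $\ell'$. Moreover, for small $s$,
\begin{equation}\label{F.bd}
\int_{M'}\Big(\frac{F'}k\Big)^k\leq\int_M\Big(\phi+\frac{3\tau}k\Big)^k|DU|+\tau.
\end{equation}

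\smallskip
\emph{Step 6: Safe values for the slice.} If $\cS\neq\varnothing$, then $n\geq8$, and by (a) the set $(v_2,\ldots,v_{n-6})(\cS)$ is a compact null set in $T^{n-7}$. So in all cases there is a compact set $\mathcal{C}\subset T^{k-1}$, of measure at least $\theta(0)-\tau$, such that for each $y'=(y_2,\ldots,y_k)\in\mathcal{C}$,
\begin{itemize}
\item the value $(0,y')$ is safe, and
\item no $x\in\cS$ has $v_j(x)=y_j$ for all $2\leq j\leq n-6$.
\end{itemize}
This set does not depend on $\rho$ or $s$. We claim that when $\rho$ and $s$ are small, every $y'\in\mathcal{C}$ is safe for the data on $M'$. For $n\leq6$ this is clear, because $E'=0$. For $n\geq7$, given $x'\in M'\cap\spt E'$, we must find $2\leq j\leq n-6$ for which the $\ell'$--distance in $M'$ from $x'$ to $v_j^{-1}\{y_j\}$ exceeds $16$.

Suppose first that $x'\in\spt E$. By \eqref{confine}, we have $M'\subset K_1(0)$ for small $\rho$ and $s$. Since $(0,y')$ is safe, it follows that $x'\notin K_j(y_j)$ for some $2\leq j\leq n-6$. (For $n=7$, this says that there is no such $x'$.) This index works, because $\ell'\geq\ell$.

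Otherwise, $|x'-x|\leq5\rho$ for some $x\in\cS$. By compactness of $\cS$ and $\mathcal{C}$, there is a constant $b>0$, independent of $x$ and $y'$, such that $v_j^{-1}\{y_j\}$ has Euclidean distance at least $b$ from $x$ for some $2\leq j\leq n-6$. By \eqref{ell.bd}, any path from $x'$ to this set has $\ell'$--length at least
$$\int_{5\rho}^b\frac{c\,dt}{t}=c\log\frac b{5\rho}.$$
This exceeds $16$ for small $\rho$, which proves the claim.

Lemma \ref{top.lem}, the inductive hypothesis and \eqref{F.bd} now give
$$4\pi(\theta(0)-\tau)\,t_2\cdots t_k\|\alpha\|_{Th}\leq\int_M\Big(\phi+\frac{3\tau}k\Big)^k|DU|+\tau.$$
Letting $\tau\to0$ and using $\phi^k=W$ and \eqref{mass.bd}, we arrive at \eqref{goal}.
\end{proof}

\section{A barrier at the singular set}\label{sing.sec}

It remains to construct the function $P$ used in Step 4. Functions of this kind drive the blow--up arguments of \cite{BHHSZ,BW,BZ}. We need two--sided bounds, so we start from a scale--invariant covering estimate for $\cS$. The notation is that of the preceding proof.

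\begin{lemma}\label{barrier.lem}
If $\cS\neq\varnothing$, then there are a smooth function $P$ on $M\setminus\cS$ and a constant $C$ such that $C^{-1}r^{-3}\leq P\leq Cr^{-3}$, and $\mathcal{L}P\leq C-C^{-1}r^{-5}$ on $\Sigma$.
\end{lemma}

\begin{proof}
Put $d:=n-\frac{15}2>0$. All balls below are closed balls in $\mathbb{R}^L$. We first claim that there is $\kappa>0$ with the following property. For $x\in\cS$ and $t\leq\kappa$, the set $\cS\cap B_t(x)$ is covered by finitely many balls centered on $\cS$, with radii $t_\iota\in[\kappa t,t/2]$ satisfying $\sum t_\iota^d\leq t^d$.

If not, take a counterexample $(x_i,t_i)$ for $\kappa=1/i$. A subsequence of the sets $t_i^{-1}(\cS\cap B_{t_i}(x_i)-x_i)$ converges in the Hausdorff sense to a compact set $\cS_\infty$. By (b) and (c), this set lies in a finite union of singular sets of perimeter minimizers in an $n$--plane, so $\mathcal{H}^d(\cS_\infty)=0$. Cover $\cS_\infty$ by finitely many balls centered on it, with radii $s_\iota\leq\frac14$ and $\sum(2s_\iota)^d\leq1$. Doubling the radii, moving the centers slightly and scaling back gives an admissible cover of $\cS\cap B_{t_i}(x_i)$ for large $i$. This contradiction proves the claim.

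Let $0<\rho\leq t\leq\kappa$. Apply the claim repeatedly to each ball whose radius exceeds $\rho$. The process ends with a cover of $\cS\cap B_t(x)$ by balls with radii in $[\kappa\rho,\rho]$, and there are at most $(t/\kappa\rho)^d$ of them. Since $\cS$ is compact, it follows that every $\rho$--separated set $\mathcal{N}\subset\cS$ satisfies
\begin{equation}\label{count}
\#\big(\mathcal{N}\cap B_t(x)\big)\leq C(t/\rho)^d\quad\text{for all }x\in\mathbb{R}^L\text{ and }t\geq\rho.
\end{equation}

Now let $\rho_0$ be the Euclidean diameter of $M$, let $\rho_i:=2^{-i}\rho_0$, and let $\mathcal{N}_i$ be a maximal $\rho_i$--separated subset of $\cS$. With $a:=n-4$, define
$$P(x):=\sum_{i\geq0}\sum_{x'\in\mathcal{N}_i}\rho_i^{a-3}Q_{i,x'}(x)^{-a/2},\qquad Q_{i,x'}(x):=|x-x'|^2+\rho_i^2.$$
Since $a-3-d=\frac12$, \eqref{count} gives
\begin{equation}\label{sum.bd}
\sum_i\rho_i^{a-3}\,\#\mathcal{N}_i<\infty,
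\end{equation}
so the series converges with all derivatives away from $\cS$. Summing \eqref{count} over dyadic annuli about $x$, and using $a>d$, we see that the $i$th inner sum is at most $C\rho_i^{1/2}\max\{r,\rho_i\}^{-7/2}$. Hence $P\leq Cr^{-3}$. On the other hand, there are $i$ and $x'\in\mathcal{N}_i$ with $\rho_i\leq r(x)\leq2\rho_i$ and $|x-x'|\leq2r(x)$. This one term gives $P\geq C^{-1}r^{-3}$.

The field $Y$ and the mean curvature vector of $\Sigma$ in $\mathbb{R}^L$ are bounded. So $Q=Q_{i,x'}$ satisfies $\mathcal{L}Q\geq2(n-1)-C|x-x'|$ and $|\nabla Q|^2\leq4Q$. As $n-1-(a+2)=1$, we get
$$\mathcal{L}Q^{-a/2}\leq-aQ^{-a/2-1}\big(1-C|x-x'|\big)\leq-\frac a2Q^{-a/2-1}+C'.$$
Multiply by $\rho_i^{a-3}$ and sum, using \eqref{sum.bd}. Keeping only the negative term singled out above, we obtain $\mathcal{L}P\leq C-C^{-1}r^{-5}$.
\end{proof}

\section{Scalar curvature and the $L^p$ norms}\label{thurst.sec}

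Different exponents $p$ arise from applying Theorem \ref{slice.thm} to different metrics in the conformal class of $g$.

\begin{lemma}\label{conf.lem}
Suppose that $p>k$, or that $p=k$ and $R_M\geq-1$. Let $v\in\alpha$ and $G_j\geq t_j|dv_j|$ be smooth, with $t_j>0$, and let $\eta>0$. Then there is a smooth $\phi>0$ such that
\begin{multline}\label{phi.eq}
-\frac{p+k}{k}\Delta\phi^k+\big(R_M+c_p|d\log\phi|^2\big)\phi^k\\
=\phi^{p-1}\sum_jG_j-(k+1)\phi^p+\eta
\end{multline}
and
\begin{equation}\label{phi.low}
4\pi\,t_1\cdots t_k\|\alpha\|_{Th}\leq\int_M\phi^p.
\end{equation}
\end{lemma}

\begin{proof}
Put $b:=p-k-1$ and $B:=\frac k2(2k+1+b^2)$, and note that $k(p+k)-B=c_p$. In terms of $\varphi=\log\phi$, equation \eqref{phi.eq} reads
\begin{equation}\label{phi.eq.2}
R_M-(p+k)\Delta\varphi-B|d\varphi|^2=\phi^b\sum_jG_j-(k+1)\phi^{b+1}+\eta\phi^{-k}.
\end{equation}
The right side exceeds $R_M$ for small constant $\phi$, and is less than $R_M$ for large constant $\phi$. So Lemma \ref{pde.lem} provides a solution.

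Let $\tilde g:=\phi^{2b}g$ and $\xi_0:=\phi^{k(1-b)/2}$. The conformal transformation laws give
\begin{align*}
\phi^{2b}R_{\tilde g}&=R_M-2(k+1)b\,\Delta\varphi-k(k+1)b^2|d\varphi|^2,\\
\phi^{2b}\,\xi_0^{-1}\Delta_{\tilde g}\xi_0&=\tfrac12k(1-b)\Delta\varphi+\tfrac14k^2(1-b^2)|d\varphi|^2.
\end{align*}
Thus the left side of \eqref{phi.eq.2} is $\phi^{2b}(R_{\tilde g}-\gamma_k\xi_0^{-1}\Delta_{\tilde g}\xi_0)$. Set
$$\tilde G_j:=\phi^{-b}G_j\geq t_j|dv_j|_{\tilde g},\qquad\tilde F:=(k+1)\phi^{1-b}.$$
Then $\xi_0$ is a positive supersolution for the operator $-\gamma_k\Delta_{\tilde g}+R_{\tilde g}+\tilde F-\sum_j\tilde G_j$, which is therefore nonnegative. Since $(k+1)(1-b)+nb=p$, Theorem \ref{slice.thm} applied to $\tilde g$ gives \eqref{phi.low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Since $\|\alpha\|_{Th}>0$, each $\alpha_j$ is nonzero, so $\|\alpha_j\|_{L^p}>0$. Suppose that $\lambda>0$ satisfies
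\begin{equation}\label{lam.hyp}
\int_M\big(R_M+c_p|d\log\phi|^2\big)\phi^k\geq-\lambda\|\phi\|_{L^p}^k\quad\text{for all smooth }\phi>0.
\end{equation}
By homogeneity, it is enough to show that
\begin{equation}\label{lam.concl}
4\pi\|\alpha\|_{Th}\leq\lambda\prod_j\|\alpha_j\|_{L^p}.
\end{equation}

Assume first that $p>k$. Define $X>0$ by $X^{p-k}=\lambda$, and put $t_j:=X/\|\alpha_j\|_{L^p}$. Choose smooth maps $v^i\in\alpha$ with $\|dv_j^i\|_{L^p}\to\|\alpha_j\|_{L^p}$, and set
$$G_j^i:=(t_j^2|dv_j^i|^2+i^{-2})^{1/2},\qquad\eta_i:=1/i,$$
so that $\|G_j^i\|_{L^p}\to X$. Let $\phi_i$ be given by Lemma \ref{conf.lem}, and put $X_i:=\|\phi_i\|_{L^p}$. Integrating \eqref{phi.eq} gives
\begin{multline}\label{int.id}
(k+1)X_i^p+\int_M\big(R_M+c_p|d\log\phi_i|^2\big)\phi_i^k\\
=\sum_j\int_M\phi_i^{p-1}G_j^i+\eta_i\Vol(M).
\end{multline}
By \eqref{lam.hyp} and H\"older's inequality,
$$(k+1)X_i^p\leq X^{p-k}X_i^k+k(X+o(1))X_i^{p-1}+o(1).$$
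This forces $\limsup X_i\leq X$. Then \eqref{phi.low} gives $4\pi t_1\cdots t_k\|\alpha\|_{Th}\leq X^p$, which is \eqref{lam.concl}.

Now let $p=k$. For $k<p'<n$ we have $c_{p'}\geq c_k$. By H\"older's inequality, \eqref{lam.hyp} therefore holds with exponent $p'$ and constant $\lambda\Vol(M)^{1-k/p'}$. Apply the first case and let $p'\downarrow k$, noting that $\limsup\|\alpha_j\|_{L^{p'}}\leq\|\alpha_j\|_{L^k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thurst.thm}]
We may assume that $\|\alpha\|_{Th}>0$. Since $c_p\geq0$, H\"older's inequality shows that the integral in \eqref{main.ineq} is at least $-\|R_M^-\|_{L^q}\|\phi\|_{L^p}^k$. This proves \eqref{thurst.bd}.

Suppose that equality holds and $p>1$, and put $\lambda:=\|R_M^-\|_{L^q}>0$. If $p>k$, define $X$ as above. If $p=k$, rescale $g$ so that $\lambda=1$ and take $X=1$; then $R_M\geq-1$, so Lemma \ref{conf.lem} applies. Let $v_j$ be a $W^{1,p}$ map minimizing $\|dv_j\|_{L^p}$ in the class $\alpha_j$. Run the preceding argument with $t_j=X/\|\alpha_j\|_{L^p}$ and with $v_j^i\to v_j$ in $W^{1,p}$.

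Equality and \eqref{phi.low} give $X_i\geq X$, so $X_i\to X$. Each estimate applied to \eqref{int.id} must then be asymptotically sharp:
$$c_p\int_M|d\log\phi_i|^2\phi_i^k\to0,\qquad\int_MR_M\phi_i^k\to-X^p,\qquad\int_M\phi_i^{p-1}t_j|dv_j|\to X^p.$$
By the last limit and the uniform convexity of $L^{p/(p-1)}$, the $\phi_i$ converge in $L^p$ to a function $\phi$ which equals $t_j|dv_j|$ for every $j$. By the second limit and the equality case of H\"older's inequality, $R_M\phi^k=-\phi^p$. Passing to the limit in \eqref{phi.eq} in the sense of distributions, we find $\Delta\phi^k=0$. So $\phi$ is a positive constant, $R_M$ is a negative constant, and each $|dv_j|$ is constant. The equation $d^*(|dv_j|^{p-2}dv_j)=0$ now shows that $v_j$ is harmonic, and hence smooth.

We finish with a variation of the metric. For metrics $g'$ on $M$, put
$$\Phi(g'):=\|R_{g'}^-\|_{L^{n-1}(g')}\prod_j\|dv_j\|_{L^{n-1}(g')}.$$
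The case $p=q=n-1$ of \eqref{thurst.bd} gives $\Phi(g')\geq4\pi\|\alpha\|_{Th}$. Equality holds at $g$, because $R_M$ and the $|dv_j|$ are constant. Let $\omega_j:=dv_j/|dv_j|$, fix an index $i$, and consider $g_s:=g+s\,\omega_i\otimes\omega_i$. As $\omega_i$ is harmonic and of unit length, $\omega_i\otimes\omega_i$ has constant trace and zero divergence. With the Bochner formula, this gives
$$\partial_s|_{s=0}R_{g_s}=-Ric(\omega_i,\omega_i)=|D\omega_i|^2.$$
The logarithmic derivatives of the volume form and of $|dv_j|_{g_s}$ are $\frac12$ and $-\frac12\langle\omega_i,\omega_j\rangle^2$, respectively. Therefore
$$0=\frac{d}{ds}\Big|_{s=0}\log\Phi(g_s)=-\frac1{\Vol(M)}\int_M\Big(\frac{|D\omega_i|^2}{|R_M|}+\frac12\sum_{j\neq i}\langle\omega_i,\omega_j\rangle^2\Big).$$
So the $\omega_j$ are parallel and orthonormal. If $\Sigma$ is a component of a fiber of $v$, the flows of the dual vector fields define a local isometry $\Sigma\times\mathbb{R}^k\to M$. By completeness this is a covering, and $R_\Sigma=R_M$ is a negative constant.
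\end{proof}

To show that the constant is optimal in each class, we iterate the neck--stretching construction of \cite{KM,St}.

\begin{proof}[Proof of Corollary \ref{char.cor}]
Fix $p$ and $q$, both of which are finite. We prove the following statement by induction on $d\geq0$. Given a closed, oriented, possibly disconnected manifold $N^{d+2}$, a class $\alpha\in[N:T^d]$ and $\delta>0$, there are a metric on $N$, a Lipschitz map $v\in\alpha$ and numbers $t_1,\ldots,t_d>0$ such that each of
\begin{equation}\label{three}
\Vol(N),\qquad\int_N(R_N^-)^q,\qquad\int_N|t_jdv_j|^p\quad(1\leq j\leq d)
\end{equation}
is at most $(4\pi\|\alpha\|_{Th}+\delta)t_1\cdots t_d$.

For $d=0$, we have $\|\alpha\|_{Th}=\chi_-(N)$. Give each component of negative Euler characteristic a metric with $R_N\equiv-1$, and give the others round or flat metrics of small area.

For $d\geq1$, take a map and a regular value $y$ attaining the minimum in \eqref{th.def}. After a small change of $y$, we may assume that $y_1$ is a regular value of the first component of the map. The corresponding hypersurface $N'$ is dual to $\alpha_1$, and $\alpha'=(\alpha_2,\ldots,\alpha_d)|_{N'}$ has $\|\alpha'\|_{Th}\leq\|\alpha\|_{Th}$. Apply the inductive hypothesis to $N'$ with $\delta/2$. Extend the resulting metric and maps $v_2,\ldots,v_d$ to $N$, in the correct homotopy classes, so that they are products on a collar $N'\times[0,1]$. Now replace the collar with $N'\times[0,t_1]$, and let $v_1(x,s)=s/t_1$ there and $v_1=0$ elsewhere. As $t_1\to\infty$, each quantity in \eqref{three} is at most
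$$(4\pi\|\alpha\|_{Th}+\delta/2)t_1\cdots t_d+O(1).$$
This completes the induction.

The norms $\|\alpha_j\|_{L^p}$ are unchanged if we allow Lipschitz maps. Taking $N=M$ and using $\frac1q+\frac kp=1$, we therefore obtain a metric with
$$\|R_M^-\|_{L^q}\prod_j\|\alpha_j\|_{L^p}\leq4\pi\|\alpha\|_{Th}+\delta.$$
Together with \eqref{thurst.bd}, this proves the corollary.
\end{proof}

\section{The range of exponents and a volume comparison}\label{other.sec}

Both remaining proofs use Kneser's inequality \cite{Kn}: if $\Sigma$ is a closed, connected, oriented surface of genus at least two, then any map $f$ to $\Sigma$ from a closed, oriented surface $\Gamma$ satisfies $\chi_-(\Gamma)\geq|\deg f|\,|\chi(\Sigma)|$.

\begin{proof}[Proof of Theorem \ref{sharp.thm}]
Let $\alpha$ be the class of the projection $(x_1,\ldots,x_k):\Sigma\times T^k\to T^k$. Every regular fiber of a map in $\alpha$ projects to $\Sigma$ with degree $\pm1$, so $\|\alpha\|_{Th}=|\chi(\Sigma)|$. Let $g_\Sigma$ have scalar curvature $-1$, so that its area is $a:=4\pi\|\alpha\|_{Th}$. For a nonconstant smooth function $\varphi=\varphi(x_1)$ and large $L$, put $\phi:=e^\varphi$ and
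$$g:=\phi^{-2}(L^2dx_1^2+dx_2^2+\cdots+dx_k^2)+\phi^{k-p}g_\Sigma.$$
The volume density is $L\phi^{-p}$, while $|dx_1|=\phi/L$ and $|dx_j|=\phi$ for $j\geq2$. Hence
$$\prod_j\|\alpha_j\|_{L^p}\leq L^{-1}(La)^{k/p}.$$

The level sets of $x_1$ have unit normal $\partial_t=L^{-1}\phi\,\partial_{x_1}$ and scalar curvature $-\phi^{p-k}$. They are equidistant, with
$$H=-(p-1)\varphi_t,\qquad|A|^2=\big(k-1+\tfrac12(p-k)^2\big)\varphi_t^2.$$
From $R_g=-\phi^{p-k}-2H_t-H^2-|A|^2$, we get $R_g=-\phi^{p-k}(1-L^{-2}\mathcal{E})$, where
$$\mathcal{E}:=\phi^{n-p}\Big[2(p-1)(\varphi''+\varphi'^2)-\big((p-1)^2+k-1+\tfrac12(p-k)^2\big)\varphi'^2\Big].$$
Integrating by parts,
$$I:=\int_0^1\mathcal{E}\,dx_1=\frac12\big[(p-n)^2-2(n-1)(n-2)\big]\int_0^1\phi^{n-p}\varphi'^2\,dx_1>0.$$
Since $(p-k)q=p$, we have $\|R_g^-\|_{L^q}=(La)^{1/q}(1-L^{-2}I+O(L^{-4}))$. Thus, for large $L$,
$$\|R_g^-\|_{L^q}\prod_j\|\alpha_j\|_{L^p}\leq a\big(1-L^{-2}I+O(L^{-4})\big)<4\pi\|\alpha\|_{Th}.$$
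For $n=3$, this threshold and $p_n$ both equal $5$, so the last assertion follows from Theorem \ref{thurst.thm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vol.cor}]
The directions of the parallel one--forms on $\mathbb{T}$ with integral periods are dense. So, given $\delta>0$, there are linearly independent forms $a_1,\ldots,a_k$ of this kind with
$$\prod_j|a_j|\leq(1+\delta)|a_1\wedge\cdots\wedge a_k|.$$
They define a map $\mathbb{T}\to T^k$ whose degree has absolute value $D:=|a_1\wedge\cdots\wedge a_k|\Vol(\mathbb{T})$. Let $\alpha$ be the class of the composition $M\to\mathbb{T}\to T^k$. The first component of $f$ maps each regular fiber of a map in $\alpha$ to $\Sigma$ with degree $\pm D\deg f$, so
$$\|\alpha\|_{Th}\geq D|\deg f|\,|\chi(\Sigma)|.$$
The Lipschitz bound gives $\|\alpha_j\|_{L^k}\leq|a_j|\Vol(M)^{1/k}$. By \eqref{thurst.bd} with $p=k$,
$$4\pi|\chi(\Sigma)|\,|\deg f|\Vol(\mathbb{T})\leq2(1+\delta)\Vol(M).$$
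Since $\Sigma$ has area $2\pi|\chi(\Sigma)|$, letting $\delta\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi and J. Zhu, A proof for the Riemannian positive mass theorem up to dimension 19, preprint, 2026.

\bibitem{BZ} Y. Bi and J. Zhu, Positive scalar curvature obstructions via singular dimension descent, arXiv:2606.20528.

\bibitem{BS} H. Bray and D. Stern, Scalar curvature and harmonic one-forms on three-manifolds with boundary, arXiv:1911.06803.

\bibitem{BW} S. Brendle and Y. Wang, A dimension descent scheme for the positive mass theorem in arbitrary dimension, arXiv:2604.08473.

\bibitem{CJ} L. Chen and K. Jin, A sharp hyperbolic volume bound for hypersurfaces in $M^3\times\mathbb{S}^1$, arXiv:2608.24057.

\bibitem{Gro} M. Gromov, Four lectures on scalar curvature, arXiv:1908.10612.

\bibitem{Hir} S. Hirsch, A universal Bochner formula for scalar curvature, arXiv:2601.10618.

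\bibitem{Kn} H. Kneser, Die kleinste Bedeckungszahl innerhalb einer Klasse von Fl\"achenabbildungen, \emph{Math. Ann.} 103 (1930), 347--358.

\bibitem{KM} P. Kronheimer and T. Mrowka, Scalar curvature and the Thurston norm, \emph{Math. Res. Lett.} 4 (1997), 931--937.

\bibitem{LeB} C. LeBrun, On the scalar curvature of 4-manifolds, arXiv:2105.10785.

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, The positive mass theorem with arbitrary ends, arXiv:2103.02744.

\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Mor} F. Morgan, Regularity of isoperimetric hypersurfaces in Riemannian manifolds, \emph{Trans. Amer. Math. Soc.} 355 (2003), 5041--5052.

\bibitem{Per} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem{Rez} A. Reznikov, Yamabe spectra, arXiv:dg-ga/9411002.

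\bibitem{SY1} R. Schoen and S.-T. Yau, Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature, \emph{Ann. of Math.} 110 (1979), 127--142.

\bibitem{SY2} R. Schoen and S.-T. Yau, On the structure of manifolds with positive scalar curvature, \emph{Manuscripta Math.} 28 (1979), 159--183.

\bibitem{Sha} Z. Sha, The 2-systole on compact K\"ahler surfaces with positive scalar curvature, arXiv:2601.02901.

\bibitem{St} D. Stern, Scalar curvature and harmonic maps to $S^1$, arXiv:1908.09754.

\bibitem{Th} W. Thurston, A norm for the homology of 3-manifolds, \emph{Mem. Amer. Math. Soc.} 59 (1986), no. 339, 99--130.

\bibitem{Zhu} J. Zhu, Rigidity of area-minimizing 2-spheres in $n$-manifolds with positive scalar curvature, \emph{Proc. Amer. Math. Soc.} 148 (2020), 3479--3489.

\end{thebibliography}

\end{document}
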